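\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Main}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}
\newcommand{\f}[1]{\mathfrak{#1}}
\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\si}{\sigma}
\newcommand{\gm}{\gamma}
\newcommand{\Dt}{\Delta}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\smallsetminus}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\sR}{{}^*\!R}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
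\DeclareMathOperator{\holim}{holim}

\begin{document}

\title[A uniform Weyl bound]{Truncated affine Springer fibers and a uniform
Weyl bound for characters of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field, with $p$ large.
We bound the normalized character $|D(\gm)|^{1/2}\Theta_\pi(\gm)$ by a constant
that depends only on the rank of $G$. In particular, it is independent of the
residue field.

The bound is proved for all tempered representations of depth zero. For
supercuspidal representations of any depth, it is proved unless a break of $\pi$
and a break of $\gm$ lie strictly between the same two consecutive integers. So
it always holds on unramified tori. It comes from a vanishing theorem for the
cohomology of truncated affine Springer fibers with Artin--Schreier coefficients.
\end{abstract}
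\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a finite extension of $\B{Q}_p$ with ramification index $e_F$,
normalized valuation $v$ and residue field of cardinality $q$. Let $G$ be a
connected reductive group over $F$ with Lie algebra $\g$, and let $D$ denote the
Weyl discriminant on $G$ or $\g$. For an irreducible representation $\pi$ of
$G(F)$ with character $\Theta_\pi$, we set $\Phi_\pi:=|D|^{1/2}\Theta_\pi$.

For a compact Lie group, Weyl's formula bounds $|\Phi_\pi|$ by the order of the
Weyl group. The $p$-adic situation is less transparent. Already in depth zero,
character values are traces of Frobenius on the homology of affine Springer
fibers \cite{BV2}, and the size of this homology is unbounded. A bound for
$\Phi_\pi$ that is independent of $q$ therefore amounts to a sharp estimate of
weights, together with a control of the lower order terms.

In the next three theorems $C$ is a constant that depends only on the absolute
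rank of $G$, and we assume that $p>Ce_F$.

\begin{Main}\label{T:zero}
For every irreducible tempered representation $\pi$ of $G(F)$ of depth zero and
every regular semisimple $\gm\in G(F)$, we have $|\Phi_\pi(\gm)|\leq C$.
\end{Main}

The \emph{breaks} of $\gm$ are the numbers $v(\alpha(\gm)-1)$, where $\alpha$ runs
over the absolute roots of its connected centralizer. The \emph{breaks} of a
supercuspidal representation are the depths $r_0<\dots<r_{d-1}$ attached to the
steps $G^0\subsetneq\dots\subsetneq G^d=G$ of its Yu datum. Two sets of real
numbers are called \emph{non-resonant} if no open interval $(n,n+1)$ with
$n\in\B{Z}$ meets both of them.

\begin{Main}\label{T:sc}
Let $\pi$ be an irreducible unitary supercuspidal representation of $G(F)$, and
let $\gm\in G(F)$ be regular semisimple. If the breaks of $\pi$ and of $\gm$ are
non-resonant, then $|\Phi_\pi(\gm)|\leq C$.
\end{Main}

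The hypothesis holds for all $\pi$ if $\gm$ lies in an unramified torus. It holds
for all $\gm$ if the breaks of $\pi$ are integers, for example if $G^0$ splits
over an unramified extension.

Theorem~\ref{T:sc} rests on its counterpart for Lie algebras. For regular
semisimple $X,Y\in\g$, let $\mu_X$ be the Liouville measure on the orbit of $X$,
and set $\iota(X,Y):=|D(Y)|^{1/2}\wh{\mu}_X(Y)$ (see \ref{E:conv}).

\begin{Main}\label{T:lie}
If the sets $\{-v(\alpha(X))\}_\alpha$ and $\{v(\alpha(Y))\}_\alpha$ are
non-resonant, then $|\iota(X,Y)|\leq C$.
\end{Main}

We do not know whether the last two theorems remain true in the resonant case.
Our method does not reach it.

Let us compare this with earlier work. Harish-Chandra \cite{HC} showed that
$\Phi_\pi$ and $\iota(X,\cdot)$ are locally bounded, and Herb \cite{He} studied
global bounds for $\iota$ over a fixed field. Cluckers, Gordon and Halupczok
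\cite{CGH} obtained bounds in which the field varies, at the cost of an
unspecified power of $q$. For a fixed group and elliptic $\gm$, Kim, Shin and
Templier \cite{KST} bounded supercuspidal characters by a power, smaller than
one, of the formal degree. The bounds known to us that depend neither on $q$ nor
on $\pi$ are read off from explicit character formulas, such as \cite{SaS} for
$SL_2$.

The geometric input is as follows. Suppose that $G$ is semisimple and simply
connected over $\B{F}_q((t))$, and that $\ad X$ and $\ad Y$ have integral
eigenvalues. The sum of the $\wh{\mu}_{X'}(Y)$ over the stable class of $X$ is the
trace of Frobenius on Artin--Schreier cohomology groups $H^i(X,Y)$, which have
weights at most $i$ (see \ref{E:coh}).

\begin{Main}\label{T:van}
We have $H^i(X,Y)=0$ for $i>v(D(Y))$.
\end{Main}

Bezrukavnikov and Varshavsky \cite{BV1} proved that the homology of a
sufficiently regular truncation of an affine Springer fiber injects into that of
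the whole fiber. We use truncated fibers of $Y$ at all parahoric levels at once,
with coefficients determined by $X$. For large truncations the resulting complex
does not depend on the truncation, and it computes $H^*(X,Y)$. A dimension count
then gives Theorem~\ref{T:van} with a loss equal to the rank $d$ of the lattice
that acts on the fiber. The main point is to recover this loss, which we do by
moving the center of the truncation over a large sphere of dimension $d-1$.

Here is the plan. Section 1 establishes an Euler--Poincar\'e formula for Fourier
transforms of invariant distributions. Section 2 lifts it to cohomology and
proves Theorem~\ref{T:van}. Section 3 turns this into bounds with uniform
constants, and shows that bounded germs are combinations of regular orbital
integrals with bounded coefficients. In Section 4 these results are combined with
Spice's expansions \cite{Sp} to prove Theorems~\ref{T:zero}--\ref{T:lie}.

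\section{An Euler--Poincar\'e formula}

\subsection{Preliminaries}

\begin{Emp}\label{E:conv}
{\bf Conventions.}
(a) We fix a bound for the absolute ranks of all groups. The letter $C$ denotes
constants that depend only on this bound. The field $F$ is either $p$-adic with
$p>Ce_F$, or $k((t))$ with $p>C$. In particular, all tori are tame. We write
$\C{O}$, $\varpi$ and $k$ for the ring of integers, a uniformizer and the residue
field. If $F=k((t))$, we set $K:=\ov{k}((t))$ and use the same notation over $K$.

(b) For a point $z$ of the building $\C{B}=\C{B}(G)$, we have Moy--Prasad
filtrations $G_{z,r}$ and $\g_{z,r}$, and the reductive quotient $\s{G}_z$ with
Lie algebra $\s{g}_z$. At depths $0$ and $0+$ we may replace $z$ by its facet. We
set $\g_r:=\bigcup_z\g_{z,r}$. The function
$d_Z(z):=\sup\{r\mid Z\in\g_{z,r}\}$ is continuous and concave. The adjoint action
is written $gZ$.

(c) Fix a character $\psi$ of $F$ that is trivial on $\varpi\C{O}$ but not on
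$\C{O}$. Fix an invariant form on $\g$ such that $\g_{z,r}^*=\g_{z,(-r)+}$, where
$\f{a}^*:=\{Z\mid\lan Z,\f{a}\ran\subseteq\varpi\C{O}\}$. For semisimple $G$ the
Killing form will do. We set $\psi_Y:=\psi(\lan\cdot,Y\ran)$. Lie algebras carry
self-dual measures, and groups the corresponding ones. Thus
\begin{equation}\label{Eq:vol}
\vol(\g_{z,0+})=|\s{g}_z(k)|^{-1/2},\qquad
\vol(G_{z,0})=|\s{G}_z(k)|\,|\s{g}_z(k)|^{-1/2}.
\end{equation}
For a regular semisimple $X$ with centralizer $T_X$, we have
\[
\mu_X(f)=|D(X)|^{1/2}\int_{G(F)/T_X(F)}f(gX)\,dg.
\]
Let $\mu_X^{\st}$ be the sum of the $\mu_{X'}$ over the orbits in the stable class
of $X$, of which there are at most $C$. We define $\iota^{\st}$ accordingly.

(d) We have $\iota(aX,Y)=\iota(X,aY)$ for $a\in F^\times$. The central components
of $X$ and $Y$ contribute to $\iota(X,Y)$ only a value of $\psi$. A change of the
form rescales the simple components of $X$ by units. An orbit of $G(F)$ is a union
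of at most $C$ orbits of $G^{\mathrm{sc}}(F)$. We will use these remarks to pass
to semisimple simply connected groups with the Killing form.
\end{Emp}

\subsection{Truncations}

In the rest of this section $G$ is semisimple and simply connected. In this
subsection the ground field is $F$ or $K$.

\begin{Emp}\label{E:setup}
{\bf Set-up.}
(a) Fix a regular semisimple $Y\in\g_0$, and set $m:=v(D(Y))$. Let
$\C{A}_Y\subseteq\C{B}$ be the building of $T_Y$, which is a flat, and let
$o\in\C{A}_Y$.

(b) For $S\subseteq\g$, the set $\C{B}(S):=\{z\mid S\subseteq\g_{z,0}\}$ is a
convex subcomplex. For a subcomplex $A$ we set
$\g(A):=\bigcup_{z\in A}\g_{z,0}$. For $n\geq0$ we set
\[
B(o,n):=\C{B}(\g_{o,n}),\qquad A(o,n):=B(o,n)\cap\C{B}(Y).
\]
Let $\delta(z,z'):=\max_\alpha|\alpha(z-z')|$, computed in an apartment. Then
$B(o,n)$ lies between the $\delta$-balls of radii $n$ and $n+1$ around $o$, and
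$B(o,n)\subseteq B(o',n+\delta(o,o'))$.

(c) Let $J=G_{z,a}$ with $a>0$. We say that $Z\in\g$ \emph{oscillates under $J$} if
the map $g\mapsto\lan gZ-Z,Y\ran \bmod\varpi\C{O}$ factors through a Moy--Prasad
quotient $G_{z,a}/G_{z,b}\simeq\g_{z,a}/\g_{z,b}$, on which it is $\C{O}$-linear
and nonzero. Over $F$, this implies that $\int_J\psi_Y(gZ)\,dg=0$.
\end{Emp}

\begin{Lem}\label{L:far}
(a) There exists $n_0$, independent of $o$, such that
$\g_0\cap\g_{o,-m}\subseteq\g(B(o,n_0))$.

(b) If $Z\in\g_0$ and $d_Z(o)=-r<-m$, then $Z$ oscillates under $G_{o,(r/2)+}$.
\end{Lem}

\begin{proof}
(a) For $Z\in\g_0\cap\g_{o,-m}$, take an apartment through $o$ that meets
$\C{B}(Z)$. Its intersection with $\C{B}(Z)$ is given by inequalities $a\geq0$,
where the $a$'s are affine functions whose gradients are roots and which satisfy
$a(o)\geq-m$. The gradients lie in a fixed finite set. Hence this non-empty
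polyhedron has a point at distance at most $Cm$ from $o$.

(b) The decomposition $\g=\f{t}_Y\oplus\f{t}_Y^\perp$ is compatible with the
filtration at $o$. The leading term of $Z$ is nilpotent, since $Z\in\g_0$ and
$r>0$. Leading terms of elements of $\f{t}_Y$ are semisimple. So the
$\f{t}_Y^\perp$-component of $Z$ has depth $-r$. As $v(\alpha(Y))\leq m/2<r/2$ for
all $\alpha$, we get $[Z,Y]\notin\g_{o,-r/2}$. Now if $g$ corresponds to
$V\in\g_{o,(r/2)+}/\g_{o,r+}$, then
$\lan gZ-Z,Y\ran\equiv\lan V,[Z,Y]\ran$.
\end{proof}

The next lemma adapts the instability argument of Kempf \cite{Ke}. Write
$B:=B(o,n)$ and $A:=A(o,n)$.

\begin{Lem}\label{L:opt}
Let $Z\in\g(B)\sm\g(A)$. The function $d_Y$ attains its maximum $-r<0$ on
$B\cap\C{B}(Z)$. Among the points where it does so, there is a unique one
$z=z(Z)$ closest to $o$ in the Euclidean metric. Moreover,

(a) the points $z(Z)$ lie in finitely many $G_{o,0}$-orbits;

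(b) for $g\in G_{z,0+}$, we have $gZ\in\g(B)\sm\g(A)$ and $z(gZ)=z$;

(c) the element $Z$ oscillates under $G_{z,r}$.
\end{Lem}

\begin{proof}
Up to $G_{o,0}$ there are finitely many facets $\si\subseteq B$, and finitely many
possibilities for $d_Y|_{\ov{\si}}$. This gives the existence of the maximum and
part~(a). Uniqueness follows from convexity. By convexity again, $z$ is
characterized by conditions in an arbitrarily small neighborhood of itself. Such
a neighborhood is fixed by $G_{z,0+}$, which gives part~(b).

For part~(c), let $e\in\g_{z,-r}/\g_{z,(-r)+}$ and $\ov{Z}\in\s{g}_z$ be the images
of $Y$ and $Z$. We have to show that $[\ov{Z},e]\neq0$. The element $e$ is
nilpotent, since $Y\in\g_0$. By the graded Jacobson--Morozov theorem
\cite[Section~4.2]{DB2}, there is a cocharacter $\lambda$ of $\s{G}_z$ for which
$e$ has weight $2$ and the centralizer of $e$ in $\s{g}_z$ has non-negative
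weights. Lift $\lambda$ to a split torus whose apartment contains $z$, and set
$z':=z+\epsilon\lambda$ for small $\epsilon>0$. Then $d_Y(z')>-r$. Moreover,
$\g_{z',0}$ contains every element of $\g_{z,0}$ whose reduction commutes with $e$.

Since $[\g_{o,n},Y]\subseteq\g_{o,n}\subseteq\g_{z,0}$, this applies to all
elements of $\g_{o,n}$, so $z'\in B$. If $[\ov{Z},e]=0$, then also
$z'\in\C{B}(Z)$, which contradicts maximality.
\end{proof}

\subsection{The formula}

Let $\Dt$ be an invariant distribution on $\g(F)$ supported on $\g_0$. For a facet
$\si$, we define functions on $\s{g}_\si(k)$ by
\[
\Dt_\si(\ov{Z}):=\Dt(1_{Z+\g_{\si,0+}}),\qquad
\wh{\Dt}_\si(\ov{Y}):=\sum_{\ov{Z}}\Dt_\si(\ov{Z})\psi(\lan\ov{Z},\ov{Y}\ran).
\]
The mean value of $\wh{\Dt}$ on a coset $Y+\f{a}^*$ is $\Dt(\psi_Y1_{\f{a}})$. In
particular, $\wh{\Dt}_\si(\ov{Y})$ is its mean value on $Y+\g_{\si,0+}$.

The following is a Lie algebra analog of the character formulas of \cite{ScS,MS}
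(compare also \cite{BKV}). It contains a form of the depth zero homogeneity
theorem of Waldspurger and DeBacker \cite{DB1}.

\begin{Prop}\label{P:EP}
For $n\geq n_0$, we have
\[
\wh{\Dt}(Y)=\Dt(\psi_Y1_{\g_{o,-m}})
=\sum_{\si\subseteq A(o,n)}(-1)^{\dim\si}\wh{\Dt}_\si(\ov{Y}).
\]
\end{Prop}

\begin{proof}
If a compact open set $V$ is $J$-invariant and all its points oscillate under $J$,
then $\Dt(\psi_Y1_V)=0$. By Lemma~\ref{L:far}(b), the number $\Dt(\psi_Y1_V)$ is
therefore the same for all $G_{o,0+}$-invariant compact open sets
$V\supseteq\g_0\cap\g_{o,-m}$. Taking for $V$ a large lattice gives the first
equality. We may also take $V=\g(B)$, and Lemma~\ref{L:opt} allows us to replace
this set by $\g(A)$. Finally,
$1_{\g(A)}=\sum_{\si\subseteq A}(-1)^{\dim\si}1_{\g_{\si,0}}$, because each
$A\cap\C{B}(Z)$ is convex.
\end{proof}

\section{Affine Springer fibers}

In this section $G$ is semisimple and simply connected over $F=k((t))$, and
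$X,Y\in\g(F)_0$ are regular semisimple. Buildings and lattices are taken over $K$.

\subsection{Dimension estimates}

\begin{Emp}\label{E:coh}
{\bf Cohomology.}
(a) We normalize the dimensions of lattices by $\dim\f{a}+\dim\f{a}^*=0$. Let
$V\subseteq\g(K)$ be bounded, locally closed and invariant under translation by a
small lattice $\f{a}$. We set
\[
\dim V:=\dim(V/\f{a})+\dim\f{a},\qquad
R\Gamma_c(V,\C{L}):=R\Gamma_c(V/\f{a},\C{L})[-2\dim\f{a}](-\dim\f{a}).
\]
Here $\C{L}$ is the Artin--Schreier $\ql$-sheaf attached to the constant term of
$\lan Z,Y\ran$. Accordingly, in this section $\psi$ is taken to factor through the
constant term. The choice of $\f{a}$ does not matter. Each diagram below is
finite, so a single $\f{a}$ serves for all of its terms.

(b) If $V$ is $J$-invariant and all its points oscillate under $J$, then
$R\Gamma_c(V,\C{L})=0$. Indeed, replace $J$ by a finite-dimensional quotient and
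pull $\C{L}$ back along the action map $J\times V\to V$. This only shifts the
cohomology, and the pullback has no cohomology along the fibers of the projection
to $V$.

(c) Set $m':=v(D(X))+1$, and let $U$ be the set of $G(K)$-conjugates of
$X+\f{t}_{X,m'}$. The Jacobian at $X$ of the Chevalley map $\chi|_{\f{t}_X}$ has
valuation $v(D(X))/2$. By Hensel's lemma and the vanishing of $H^1(K,T_X)$, the set
$U$ is the preimage under $\chi$ of a coset of the lattice
$d\chi_X(\f{t}_{X,m'})$.

(d) If $X\in\g_{\si,0}$, then $\f{t}_{X,m'}\subseteq\g_{\si,0+}$. Indeed, pass to a
tame splitting field of $T_X$ over which a point $z\in\si$ becomes hyperspecial.
The gradients at $X$ of the basic invariants lie in $\g_{z,0}$, and they span a
lattice that contains $\f{t}_{X,v(D(X))/2}$. So the function
$(\mu^{\st}_{X'})_\si$ is the same for all $X'\in X+\f{t}_{X,m'}(F)$.

(e) Set $u:=\dim\f{t}_{X,m'}-v(D(X))/2$, take a Frobenius-fixed $o\in\C{A}_Y$, and
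define
\[
H^i(X,Y):=H^{i+2u}_c(U\cap\g_{o,-m},\C{L})(u).
\]
By Weyl's integration formula, the Haar measure on $U\cap\g(F)$ is $q^u$ times the
mean of the $\mu^{\st}_{X'}$. By part~(d) and Proposition~\ref{P:EP}, the
alternating trace of Frobenius on $H^*(X,Y)$ is $\wh{\mu}^{\st}_X(Y)$.
\end{Emp}

By the K\"unneth formula, it suffices to prove Theorem~\ref{T:van} when $G$ is
almost simple over $K$. We assume this until the end of the section, so that
$\C{B}$ is a simplicial complex. Let $r_G$, $d_X$ and $d$ be the $K$-ranks of $G$,
$T_X$ and $T_Y$. The alcoves in $\C{B}(X)$ form the affine Springer fiber $\Fl_X$.
We write $O_{\ov{Z}}$ for the $\s{G}_\si$-orbit of $\ov{Z}\in\s{g}_\si$.

For split groups the next lemma is due to \cite{KL,Be}. We include a proof, based
on the isotropy idea of \cite{KL}, which covers all tame groups.

\begin{Lem}\label{L:dim}
We have $2\dim\Fl_X\leq v(D(X))+d_X-r_G$, and similarly for $Y$.
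\end{Lem}

\begin{proof}
Choose a point $x$ in the building of $T_X$, and an alcove $c\in\Fl_X$ with
$x\in\ov{c}$. Let $c'\in\Fl_X$. Write $\f{i}\supseteq\f{i}_+$ and
$\f{i}'\supseteq\f{i}'_+$ for the lattices of depths $0$ and $0+$ at $c$ and $c'$.
The class of $X$ in $\f{i}'/\f{i}'_+$ takes finitely many values as $c'$ varies. So
the tangent space at $c'$ to the reduced intersection of $\Fl_X$ with the cell
$G_{c,0+}c'$ embeds into $\f{b}/\f{i}'$, where
\[
\f{b}:=\f{i}'+\{V\in\f{i}_+\mid[V,X]\in\f{i}'_+\}.
\]
Since $X\in\f{i}\cap\f{i}'$, we have $\lan X,[\f{b},\f{b}]\ran\subseteq t\C{O}$.
Hence the projection $\f{b}'$ of $\f{b}$ to $\f{t}_X^\perp$ satisfies
$[X,\f{b}']\subseteq\f{b}'^*$, which gives $2\dim\f{b}'\leq v(D(X))$.

Using an apartment through $x$ and $c'$, we see that
$\f{b}\subseteq\g_{x,0}+\f{n}$ for the nilradical $\f{n}$ of a parabolic subalgebra
attached to this apartment. So an element of $\f{b}$ of negative depth at $x$ has a
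nilpotent leading term, and cannot lie in $\f{t}_X$. Thus
$\f{b}\cap\f{t}_X\subseteq\f{t}_{X,0}$. It remains to note that
$2\dim\f{t}_{X,0}=d_X$ and $2\dim\f{i}'=r_G$.
\end{proof}

\begin{Lem}\label{L:fiber}
The image of $U\cap\g_{\si,0}\to\s{g}_\si$ consists of at most $C$ orbits. The fiber
over $\ov{Z}$ has dimension at most $u-\frac12\dim O_{\ov{Z}}$.
\end{Lem}

\begin{proof}
The semisimple part of $\ov{Z}$ acts on the graded Lie algebra of $\g$ at a point
of $\si$, and its eigenvalues are the reductions of those of $\ad X$. This gives
the first assertion.

Suppose that $\si$ is an alcove. Let $\Lambda\subseteq T_X(K)$ be the cocharacter
lattice of the split part of $T_X$, embedded by means of $t$. Then
$\Lambda\backslash\Fl_X$ is of finite type \cite{KL}. Enlarge $k$ so that $\si$ and
$\Lambda$ are rational. For $X'$ in the stable class of $X$, formula
\eqref{Eq:vol} gives
\[
\mu_{X'}(\g_{\si,0})\leq Cq^{(r_G-d_X-v(D(X)))/2}\,|(\Lambda\backslash\Fl_{X'})(k)|.
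\]
All the $\Lambda\backslash\Fl_{X'}$ are forms of one space. So by
Lemma~\ref{L:dim} the right-hand side stays bounded as $k$ grows. Hence
$U\cap\g(F)_{\si,0}$ has volume $O(q^u)$, and $\dim(U\cap\g_{\si,0})\leq u$.

In general, let $N$ be the dimension of the flag variety of $\s{G}_\si$. Consider
the pairs formed by $Z\in U\cap\g_{\si,0}$ and a Borel subalgebra containing
$\ov{Z}$. By the case of alcoves, they form a set of dimension at most $u+N$. The
Borel subalgebras containing $\ov{Z}$ form a variety of dimension
$N-\frac12\dim O_{\ov{Z}}$, and the assertion follows.
\end{proof}

\subsection{The complex of a truncated fiber}

\begin{Emp}\label{E:complex}
{\bf Construction.}
(a) The facets of a given type $J$, a non-empty set of types of vertices, form a
partial affine flag variety. We call a bounded subcomplex $A\subseteq\C{B}$
\emph{algebraic} if for each $J$ its facets of type $J$ form a closed subvariety
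$A_J$. For example, $A(o,n)_J$ is the intersection of a parahoric affine Springer
fiber of $Y$ with a finite union of Schubert varieties.

(b) For an algebraic $A\subseteq\C{B}(Y)$, we set
\[
\C{X}_J(A):=\{(\si,Z)\mid\si\in A_J,\ Z\in U\cap\g_{\si,0}\},\qquad
\C{K}(A):=\holim_JR\Gamma_c(\C{X}_J(A),\C{L}).
\]
The transition maps are pullbacks along the face maps, which are proper. Homotopy
limits are taken in the derived $\infty$-category. Thus $\C{K}(A)$ is the total
complex in which the $J$-th term is shifted to the right by $|J|-1$. The complex
$\C{K}(A)$ is contravariant in $A$, and satisfies Mayer--Vietoris for finite
unions.
\end{Emp}

\begin{Lem}\label{L:convex}
If $Q$ is a non-empty convex algebraic subcomplex, then the map
$\ql\to\holim_JR\Gamma(Q_J,\ql)$ is an isomorphism.
\end{Lem}

\begin{proof}
Choose a vertex $x\in Q$ and an alcove $c_0$ with $x\in\ov{c}_0$. List the
$G_{c_0,0}$-orbits of alcoves $\C{S}_0=\{c_0\},\C{S}_1,\dots$ by non-decreasing
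dimension. Let $Q^j$ be the part of $Q$ covered by the closed alcoves of
$\C{S}_0,\dots,\C{S}_j$. Each $Q^j$ is algebraic, and $Q^0$ is a simplex. It
suffices to show that the relative complex of $(Q^j,Q^{j-1})$ is acyclic for $j>0$.

For $c\in\C{S}_j$, let $R(c)\neq\emptyset$ be the set of vertices $y$ of $c$ such
that the wall opposite to $y$ separates $c$ from $c_0$. The facets of
$Q^j\sm Q^{j-1}$ are the faces $\si\subseteq Q$ of alcoves $c\in\C{S}_j$ whose vertex
set contains $R(c)$. The orbit of such a face is isomorphic to $\C{S}_j$. So the
relative complex is $R\Gamma_c(\C{S}_j,\C{F})$, where the stalk $\C{F}_c$ is the
simplicial cochain complex spanned by these faces of $c$.

Extend the barycentric coordinates of $c$ to an apartment containing $c_0$. The
coordinates attached to vertices outside $R(c)$ are non-negative at $x$. Some
coordinate is positive at $x$, and its vertex $y$ is not in $R(c)$. Let $\si$ be as
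above. The segment from a point of $\si$ to $x$ starts in a face of $c$ whose
vertices include $y$ and those of $\si$. By convexity, the face spanned by $\si$
and $y$ lies in $Q$. Thus adding and removing $y$ is a contracting homotopy of
$\C{F}_c$.
\end{proof}

\begin{Prop}\label{P:stab}
(a) For $n\geq n_0$, we have $\C{K}(A(o,n))\simeq R\Gamma_c(U\cap\g_{o,-m},\C{L})$.

(b) If $n,n'\geq n_0$ and $B(o',n')\subseteq B(o,n)$, then the restriction
$\C{K}(A(o,n))\to\C{K}(A(o',n'))$ is an isomorphism.
\end{Prop}

\begin{proof}
(a) We show that the three natural maps
\[
R\Gamma_c(U\cap\g_{o,-m},\C{L})\leftarrow R\Gamma_c(U\cap\g(B),\C{L})\to
R\Gamma_c(U\cap\g(A),\C{L})\to\C{K}(A)
\]
are isomorphisms. For the first one, stratify the complement by $d_Z(o)$, and use
Lemma~\ref{L:far} and \ref{E:coh}(b). For the third one, use proper base change and
apply Lemma~\ref{L:convex} to $A\cap\C{B}(Z)$.

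For the second one, attach to $z\in B$ the pair $h(z):=(-d_Y(z),|z-o|)$, and order
the pairs lexicographically. In each $G(K)$-orbit of points, the conditions
$z\in B$ and $h(z)\leq h_0$ define a projective variety. Indeed, the condition
$Y\in\g_{z,r}$ is closed, and the distance to $o$ does not increase under
specialization. Now $h(z(Z))$ is the minimum of $h$ on $B\cap\C{B}(Z)$. So by
Lemma~\ref{L:opt}(a), the level sets $V$ of $Z\mapsto h(z(Z))$ are the successive
differences of a finite closed filtration of $U\cap(\g(B)\sm\g(A))$.

On a level set $V$ with value $h_0$, consider the pairs $(z,Z)$ with $Z\in V$,
$z\in B\cap\C{B}(Z)$ and $h(z)=h_0$. They form a variety that is proper and
bijective over $V$, and so has the same cohomology. Its fiber over $z$ has no
cohomology, by Lemma~\ref{L:opt}(b),(c) and \ref{E:coh}(b). Thus
$R\Gamma_c(V,\C{L})=0$.

(b) If $o=o'$, this follows from the proof of part~(a). In general, extend the
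inclusion to a chain
$B(o',n')\subseteq B(o,n)\subseteq B(o',n'')\subseteq B(o,n''')$. The composite of
any two consecutive restriction maps is an isomorphism, hence so is each of them.
\end{proof}

\begin{Lem}\label{L:rel}
For algebraic subcomplexes $A'\subseteq A\subseteq\C{B}(Y)$, the fiber of
$\C{K}(A)\to\C{K}(A')$ lies in degrees at most $2u+v(D(Y))+d$.
\end{Lem}

\begin{proof}
Fix a facet $\si$ of type $J$. Let $\C{N}$ be the $!$-pushforward of the constant
sheaf along $U\cap\g_{\si,0}\to\s{g}_\si$, normalized as in \ref{E:coh}(a). By
Lemma~\ref{L:fiber}, we have $\C{N}\in{}^pD^{\leq2u}$. Therefore its unshifted
Fourier--Deligne transform $\C{M}$ lies in ${}^pD^{\leq2u+\dim\s{g}_\si}$.

The support of $\C{N}$ has finite projection to the center of $\s{g}_\si$. So the
support of each cohomology sheaf of $\C{M}$ is invariant under translation by the
center, as well as under $\s{G}_\si$. The center has dimension $|J|-1$. Hence the
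stalk $\C{M}_{\ov{Y}}$ lies in degrees at most
\[
2u+\dim\s{g}_\si-\dim O_{\ov{Y}}-(|J|-1).
\]
This stalk is the cohomology of the fiber of $\C{X}_J(A)\to A_J$ over a facet at
which the reduction of $Y$ lies in $O_{\ov{Y}}$. Finitely many orbits occur.
Applying Lemma~\ref{L:dim} to the preimage in $\Fl_Y$ of the corresponding stratum
of $A_J$, we see that twice the dimension of this stratum is at most
\[
(v(D(Y))+d-r_G)-(\dim\s{g}_\si-r_G-\dim O_{\ov{Y}}).
\]
Adding the two bounds, we find that $R\Gamma_c(\C{X}_J(A)\sm\C{X}_J(A'),\C{L})$ lies
in degrees at most $2u+v(D(Y))+d-(|J|-1)$. The last term cancels the shift in the
total complex.
\end{proof}

\subsection{Proof of Theorem~\ref{T:van}}

If $d=0$, we apply Proposition~\ref{P:stab}(a) and Lemma~\ref{L:rel} with
$A'=\emptyset$. So assume that $d>0$.

\smallskip\noindent{\bf Step 1.}
The flat $\C{A}_Y$ has dimension $d$. Choose a large regular $d$-simplex
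$\Sigma\subseteq\C{A}_Y$ with codimension one faces $\Sigma_0,\dots,\Sigma_d$.
Triangulate its boundary by simplices of $\delta$-diameter at most $1$. For a
simplex $\tau$ with barycenter $o_\tau$, we set
\[
A_\tau:=A(o_\tau,n_0+\dim\tau).
\]
By \ref{E:setup}(b), the corresponding balls increase with $\tau$. Set
$A^i:=\bigcup_{\tau\subseteq\Sigma_i}A_\tau$ and $A':=\bigcup_iA^i$. Each $A^i$ lies
within a fixed distance of $\Sigma_i$. So $\bigcap_iA^i=\emptyset$ if $\Sigma$ is
large enough.

Choose a ball $B(o,n)$ that contains all the balls just used, and set $A:=A(o,n)$
and $\C{K}:=\C{K}(A)$. By Proposition~\ref{P:stab}(b), all maps
$\C{K}\to\C{K}(A_\tau)$ are isomorphisms.

\smallskip\noindent{\bf Step 2.}
For $\emptyset\neq I\subsetneq\{0,\dots,d\}$, set $A^I:=\bigcap_{i\in I}A^i$ and
$\Sigma_I:=\bigcap_{i\in I}\Sigma_i$. We have maps
\[
\C{K}\to\C{K}(A^I)\to\holim_{\tau\subseteq\Sigma_I}\C{K}(A_\tau),
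\]
natural in $I$. Their composite is an isomorphism, because $\Sigma_I$ is
contractible. Now take the homotopy limit over $I$. The first term becomes
$\C{K}\otimes R\Gamma(S^{d-1})$. The second becomes $\C{K}(A')$, by Mayer--Vietoris
and the emptiness of $\bigcap_iA^i$. So the restriction $\C{K}\to\C{K}(A')$ factors
as
\[
\C{K}\to\C{K}\otimes R\Gamma(S^{d-1})\to\C{K}(A'),
\]
where the first map is the unit and the second has a left inverse.

\smallskip\noindent{\bf Step 3.}
The fiber of the unit is $\C{K}[-d]$. It is therefore a direct summand of the fiber
of $\C{K}(A)\to\C{K}(A')$. By Lemma~\ref{L:rel}, the complex $\C{K}$ lies in degrees
at most $2u+v(D(Y))$. In view of Proposition~\ref{P:stab}(a), this is the assertion
of the theorem.\qed

\section{Uniform estimates in depth zero}

\subsection{From weights to uniform constants}

Theorem~\ref{T:van} gives a bound whose constant is a sum of Betti numbers. This
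sum grows with the discriminants. To remove that dependence we use motivic
functions in the Denef--Pas language \cite{CL,CGH}, in which we allow half-integral
powers of $q$.

\begin{Lem}\label{L:mot}
Let $\C{P}$ be a definable set, $\nu:\C{P}\to\B{Z}$ a definable function, and $h$ a
motivic function on $\C{P}\times k$. For a nontrivial character $\psi$ of $k$, set
$H(x):=\sum_{c\in k}h(x,c)\psi(c)$. Assume that, for large $p$,

(i) $H$ is bounded over each $p$-adic field under consideration;

(ii) over the fields $k((t))$ we have $|H|\leq b\circ\nu$, for a function $b$ that
is independent of $k$ and $\psi$.

\noindent Then, for large $p$, the function $H$ has a bound that is independent of
the field and of $\psi$.
\end{Lem}

\begin{proof}
We use elimination of valued field quantifiers, the orthogonality of the residue
field and the value group, and the decomposition of Presburger sets into affine
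copies of $\B{N}^l$. They give a finite definable partition of $\C{P}$ such that on
each piece
\[
H(x)=\sum_ja_j(\xi(x))\,n(x)^{\alpha_j}q^{\beta_j\cdot n(x)/2}.
\]
Here the sum is finite, $\alpha_j\in\B{N}^l$ and $\beta_j\in\B{Z}^l$. The definable
map $(\xi,n)$ has image $\Xi\times\B{N}^l$, where $\Xi$ and the $a_j$ depend only on
$(k,\psi)$. Moreover, $\nu$ is a function of $n$.

Fix $k$, $\psi$ and $\xi$, and view $H$ as a function of $n$. It is bounded by (i).
So, after collecting terms, none of them grows in any of the variables. Hence in
each variable $H$ is annihilated by $(T-1)\prod_{i=1}^a(T-q^{-i/2})^a$, where $T$ is
the shift and $a$ depends only on the $\alpha_j$ and $\beta_j$. Since
$q^{-i/2}\leq2^{-1/2}$, a solution of this recurrence is bounded by a constant
depending on $a$, times the maximum of its first $a^2+1$ absolute values. It
remains to apply (ii) on the cube $[0,a^2]^l$.
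\end{proof}

From now on $F$ is $p$-adic. For an invariant distribution $\Dt$ supported on
$\g_0$, we set
\[
\|\Dt\|:=\max_\si\|\Dt_\si\|_{\ell^2}.
\]
By the Plancherel formula, $\|\Dt_\si\|_{\ell^2}$ is the root mean square of
$\wh{\Dt}_\si$.

\begin{Thm}\label{T:int}
For regular semisimple $X,Y\in\g_0$, we have

(a) $|\iota(X,Y)|\leq C$;

(b) $\|\mu_X\|\leq C$.
\end{Thm}

\begin{proof}
By \ref{E:conv}(d), we may assume that $G$ is semisimple and simply connected.

\smallskip\noindent{\bf Step 1.}
We apply Lemma~\ref{L:mot} to the two functions
\begin{equation}\label{Eq:two}
\iota^{\st}(X,Y)\qquad\text{and}\qquad
q^{\dim O_{\ov{Z}}/2}\,(\mu_X^{\st})_z(\ov{Z}),
\end{equation}
with $\nu=v(D(X)D(Y))$ and $\nu=v(D(X))$, respectively.

Every facet, and every flat $\C{A}_Y$, contains a point that becomes hyperspecial
over a tame Galois extension $F'/F$ of degree at most $C$. We may assume that $F'$
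splits $G$, and in the second case also $T_Y$. The Lie algebra together with such
a point is given by a semilinear action of the Galois group on a Chevalley lattice
over $\C{O}_{F'}$, and we may require $Y$ to lie in the standard Cartan subalgebra.
These data form a definable family, as in \cite{CGH}. The stable orbits, their
symplectic forms, the lattices at the chosen point and $\dim O_{\ov{Z}}$ are
definable in this family. So the second function in \eqref{Eq:two} is motivic.

By Proposition~\ref{P:EP}, the first function equals
$|D(Y)|^{1/2}\mu^{\st}_X(\psi_Y1_{\g_{o,-m}})$, and it depends only on
$\psi|_{\C{O}}$. Averaging over the characters with the same restriction to $\C{O}$
discards the locus where $\lan Z,Y\ran\notin\C{O}$. Thus this function has the form
required in Lemma~\ref{L:mot}.

\smallskip\noindent{\bf Step 2.}
Over a fixed $p$-adic field there are finitely many groups to consider. The
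functions $(\mu_X)_\si$ are bounded in $X$, by Harish-Chandra's theorem on orbital
integrals. By Proposition~\ref{P:EP}, the functions $\wh{\mu}_X|_{\g_0}$ then form a
bounded subset of a finite-dimensional space. Each element of this space becomes
bounded after multiplication by $|D|^{1/2}$ (see \cite{HC,Ko}). This gives (i).

Over $k((t))$, consider the sets $U\cap\g_{o,-m}$ and $U\cap(Z+\g_{z,0+})$. The number
of variables, the number of equations and their degrees are bounded in terms of
$\nu$. By \cite{Ka}, so are the sums of their Betti numbers, with or without
$\C{L}$. Now (ii) follows from Theorem~\ref{T:van}, Lemma~\ref{L:fiber} and Deligne's
theorem on weights \cite{De}.

Thus both functions \eqref{Eq:two} are bounded by $C$. As in Lemma~\ref{L:fiber}, the
support of $(\mu_X)_\si$ meets at most $C$ geometric orbits. Each such orbit $O$
has at most $Cq^{\dim O}$ points. This proves (b).

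\smallskip\noindent{\bf Step 3.}
The orbits in the stable class of $X$ are indexed by $H^1(F,T_X)$. Let $\kappa$ be a
character of this group, and let $H$ be the corresponding endoscopic group. Fourier
transform commutes with endoscopic transfer, by \cite{Wa2} and \cite{Ng}. This
means that
\[
\sum_{X'}\kappa(X')\iota(X',Y)=\sum_{Y_H}\epsilon(Y_H)\,\iota^{H,\st}(X_H,Y_H).
\]
Here $X_H$ matches $X$, the element $Y_H$ runs over the at most $C$ stable classes
that match $Y$, and $|\epsilon(Y_H)|=1$. The elements $X_H$ and $Y_H$ are again
integral. So the right-hand side is bounded by Step 2, and averaging over $\kappa$
proves (a).
\end{proof}

\subsection{Expansions of bounded mass}

An \emph{expansion} of a function $\phi$ on a subset of $\g$ is an identity
$\phi=\sum_jc_j\iota(\xi_j,\cdot)$ on the regular semisimple elements of this subset,
with finitely many regular semisimple $\xi_j$. Its \emph{mass} is $\sum_j|c_j|$. A
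\emph{nilpotent distribution} is an invariant distribution supported on the
nilpotent cone.

In the proofs of this subsection we assume that $G$ is semisimple and simply
connected. This is harmless by \ref{E:conv}(d), since an expansion for
$G^{\mathrm{sc}}$ can be averaged over $G(F)$.

\begin{Lem}\label{L:sup}
For a nilpotent distribution $\Dt$, we have
$\|\Dt\|\leq C\sup_{\g_0}|D|^{1/2}|\wh{\Dt}|$.
\end{Lem}

\begin{proof}
Assume that the supremum is $1$. Weyl's integration formula and \eqref{Eq:vol} give
\[
|\wh{\Dt}_\si|\leq|\s{g}_\si(k)|^{1/2}\sum_T\int_{\f{t}_0}(\mu_Y)_\si\,dY,
\]
where $T$ runs over the at most $C$ conjugacy classes of maximal tori. So we have
to bound the $\ell^2$-norm of each integral. Let $a:=[\f{t}_0:\f{t}_{0+}]$. Each of
the $a$ cosets of $\f{t}_{0+}$ has volume $a^{-1/2}$. By Theorem~\ref{T:int}(b), it
contributes a function of norm at most $Ca^{-1/2}$. A point of $\s{g}_\si(k)$ lies in
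the support of at most $C$ of these functions, because it determines the
reductions of the eigenvalues of $\ad Y$. Hence their sum has norm at most $C$.
\end{proof}

\begin{Prop}\label{P:mass}
For a nilpotent distribution $\Dt$, the function $|D|^{1/2}\wh{\Dt}$ has an
expansion on $\g_0$ of mass at most $C\|\Dt\|$, with all $\xi_j\in\g_{0+}$.
\end{Prop}

\begin{proof}
For a function $f$ on $\s{g}_\si(k)$, let $\wt{f}$ be its inflation to $\g_{\si,0}$,
extended by zero. Let $\C{H}$ be the span of the $\wt{f}$, where $\si$ is a face of
a fixed alcove and $f$ is invariant with nilpotent support. We will show that
\begin{equation}\label{Eq:dual}
|\Dt(h)|\leq C\|\Dt\|\sup_{X\in\g_{0+}}|\mu_X(h)|\qquad\text{for }h\in\C{H}.
\end{equation}
Since $\C{H}$ is finite-dimensional, it then follows by duality that $\Dt$ agrees on
$\C{H}$ with a finite sum $\sum_jc_j\mu_{\xi_j}$ of the required kind. The two
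distributions then have the same functions $\Dt_\si$. So they have the same Fourier
transform on $\g_0$, by Proposition~\ref{P:EP}.

\smallskip\noindent{\bf Step 1.}
Consider pairs $(M,x)$, where $M$ is a Levi subgroup of a parabolic $F$-subgroup and
$x$ is a vertex of the reduced building of $M$. If a facet $\si$ of $\C{B}$ is open in
the preimage of $x$ in $\C{B}(M)$, then $\s{g}_\si=\s{m}_x$. For an invariant
function $f$ on $\s{m}_x(k)$, the class of $\wt{f}$ in the $G(F)$-coinvariants does
not depend on $\si$. Indeed, two adjacent choices have a common face $\tau$. Averaging
over $G_{\tau,0}$ gives the Harish-Chandra inductions of $f$ along two parabolic
subgroups with the same Levi factor, and these coincide.

Decomposing into inductions of cuspidal functions, we may therefore assume that
$h=\sum_i\wt{f}_i$. Here $(M_i,x_i)$ runs over the at most $C$ conjugacy classes of
pairs. Each $f_i$ is cuspidal, has nilpotent support and is invariant under the
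stabilizer of $(M_i,x_i)$. Let $b$ be the supremum in \eqref{Eq:dual}. By
Cauchy--Schwarz, it suffices to show that $\|f_i\|_{\ell^2}\leq Cb$.

\smallskip\noindent{\bf Step 2.}
We argue by induction on the semisimple $F$-rank of $M:=M_i$. By
Theorem~\ref{T:int}(b), we may discard the terms of smaller rank, at the cost of
replacing $b$ by $Cb$.

Let $X\in\f{m}$ be regular semisimple in $\g$, and let $P$ be a parabolic subgroup
with Levi factor $M$. For a cuspidal function $f$ on $\s{g}_\si(k)$, parabolic
descent gives
\[
\mu_X(\wt{f})=\sum_g\mu^M_X(\wt{gf}|_{\f{m}}).
\]
Here $g$ runs over representatives of $P(F)\backslash G(F)/G_{\si,0}$ with
$g\si\subseteq\C{B}(M)$, and only those with $\s{m}_{g\si}=\s{g}_{g\si}$ occur. The
other terms vanish by cuspidality, and the coefficients are $1$ by \eqref{Eq:vol}.
In particular, the terms of larger rank do not contribute. We obtain
$\mu_X(h)=\mu^M_X(\phi)$, where $\phi=\sum_xn_x\wt{f}_x$ is a function on $\f{m}$. In
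this sum $x$ runs over the $M(F)$-classes of vertices, the $n_x$ are positive
integers, and $f_x$ is the transport of the $f_j$ that belongs to the class of
$(M,x)$.

\smallskip\noindent{\bf Step 3.}
Let $A_M$ be the split center of $M$. All proper constant terms of $\phi$ vanish. So
the local trace formula \cite{Wa1} reduces to
\[
\sum_{T\text{ elliptic}}\frac{\vol(T(F)/A_M(F))}{|W(M(F),T)|}
\int_{\f{t}}|\mu^M_X(\phi)|^2dX
=\int_{M(F)/A_M(F)}\int_{\f{m}}\phi(gZ)\ov{\phi(Z)}\,dZ\,dg.
\]
Let $w$ be the volume of the maximal compact subgroup of $A_M(F)$. The integrand on
the left is supported on $\f{t}_{0+}$. So by \eqref{Eq:vol} the left-hand side is at
most $Cb^2/w$. Inflations of cuspidal functions from distinct vertices are
orthogonal. So the right-hand side equals
\[
\sum_xn_x^2\vol(\mathrm{Stab}_{M(F)}(x)/A_M(F))\vol(\f{m}_{x,0+})\|f_x\|^2_{\ell^2}
\geq\frac{1}{Cw}\sum_x\|f_x\|^2_{\ell^2}.
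\]
This completes the induction.
\end{proof}

\subsection{Finite Lie algebras}

We also need to bound $\|\Dt\|$ when $\wh{\Dt}$ is known only on $\g_{0+}$.

\begin{Emp}\label{E:finite}
{\bf Lusztig restriction.}
Let $\s{G}$ be a connected reductive group over $k$, and let $\s{L}$ run over the
$k$-subgroups that are Levi subgroups over $\ov{k}$. We equip invariant functions on
$\s{g}(k)$ with the root mean square norm $\|\cdot\|$. Since $p$ is large, Lusztig
induction $R_{\s{l}}$ and restriction $\sR_{\s{l}}$ have the following properties
(see \cite{Lu,Le}).

(a) They are adjoint up to a factor between $C^{-1}$ and $C$. They have norm at most
$C$, by the Mackey formula.

(b) If $S+e\in\s{l}(k)$ is a Jordan decomposition, then
$(\sR^{\s{g}}_{\s{l}}f)(S+e)=\sR^{\s{g}_S}_{\s{l}_S}(f(S+\cdot))(e)$. The right-hand side
involves only values at nilpotent elements, and the exponential map identifies it
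with the analogous operator for groups.

(c) They commute with the Fourier transform up to nonzero scalars.

(d) The invariant functions whose Fourier transform has nilpotent support have an
orthogonal basis of at most $C$ functions $R_{\s{l}}(1\otimes f)$, each of norm at
least $C^{-1}$. Here $1$ is the constant function on the center of $\s{l}$, and $f$ is
a function of norm one on $[\s{l},\s{l}](k)$ with nilpotent support. These are the
Fourier transforms of the generalized Green functions.
\end{Emp}

For an invariant function $\theta$, we set
\[
\|\theta\|_{\nil}^2:=\max_{\s{L}}\frac{1}{|[\s{l},\s{l}](k)|}
\sum_{e\in\s{l}(k)\text{ nilpotent}}|\sR_{\s{l}}\theta(e)|^2.
\]
By \ref{E:finite}(b), this depends only on the values of $\theta$ at nilpotent
elements.

\begin{Lem}\label{L:nil}
For a nilpotent distribution $\Dt$, we have
$\|\Dt\|\leq C\max_\si\|\wh{\Dt}_\si\|_{\nil}$.
\end{Lem}

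\begin{proof}
By \ref{E:finite}(b),(c), the function $\sR_{\s{l}}\wh{\Dt}_\si$ is invariant under
translation by the center of $\s{l}$. So its inner product with $1\otimes f$ is at
most $\|\wh{\Dt}_\si\|_{\nil}$ in absolute value. Now use \ref{E:finite}(a),(d).
\end{proof}

\section{Proof of Theorems~\ref{T:zero}--\ref{T:lie}}

\subsection{Asymptotic expansions}

Let $R$ be $0+$ or $1$, and write $\g_{>-R}$ for $\g_0$ or $\g_{(-1)+}$, respectively.
An element $s\in G(F)$ is called \emph{absolutely semisimple} if it has finite order
prime to $p$ modulo the center. The following results describe the shape of the
expansions that we need. They do not bound the coefficients.

\begin{Thm}[{Spice \cite[Sections 8 and 10]{Sp}; see also \cite[Section 4.3]{FKS}}]
\label{T:spice}
Let $S\in\g$ be semisimple, with centralizer $H$. Assume that $v(\alpha(S))<R$
whenever $\alpha(S)\neq0$.

(a) If $X\in\g_{>-R}$, then there is a nilpotent distribution $\Dt$ on $\f{h}$ such
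that $\iota(X,S+Z)=|D^H(Z)|^{1/2}\wh{\Dt}(Z)$ for $Z\in\f{h}_R$.

(b) Let $\Gamma\in\g$ be semisimple, with centralizer $M$. Assume that
$-v(\alpha(\Gamma))\geq R$ whenever $\alpha(\Gamma)\neq0$, and let
$X\in\Gamma+\f{m}_{>-R}$. Let $g$ run over representatives of
$M(F)\backslash\{g\in G(F)\mid gS\in\f{m}\}/H(F)$, and let $H_g$ be the centralizer of
$gS$ in $M$. Suppose that we are given expansions
\[
\iota^M(X,gS+Z)=\sum_jc_{g,j}\,\iota^{H_g}(\Gamma+\xi_{g,j},Z)\qquad(Z\in(\f{h}_g)_R)
\]
with $\xi_{g,j}\in(\f{h}_g)_{>-R}$. Then there are numbers $\epsilon_{g,j}$ of absolute
value one such that
\[
\iota^G(X,S+Z)=\sum_{g,j}\epsilon_{g,j}c_{g,j}\,
\iota^H(g^{-1}(\Gamma+\xi_{g,j}),Z)\qquad(Z\in\f{h}_R).
\]

(c) Let $\pi$ be a unitary supercuspidal representation given by the twisted Yu
construction. Let $\pi_0$ be the corresponding representation of $M:=G^0$. It is a
twist of a depth zero supercuspidal representation by a unitary character, which is
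represented on $\f{m}_{0+}$ by a central element $\Gamma\in\f{m}$. Let $s$ be
absolutely semisimple. Then part~(b) holds with $R=0+$, with $s$ in place of $S$ and
connected centralizers, and with $\Phi_{\pi_0}(gsg^{-1}\exp Z)$ and
$\Phi_\pi(s\exp Z)$ as the two left-hand sides.
\end{Thm}

In parts (b) and (c) there are at most $C$ double cosets. Indeed, both the number of
geometric classes involved and the Galois cohomology of the centralizers are
bounded in terms of the rank.

\subsection{Bounded descent}

\begin{Prop}\label{P:desc}
Let $X\in\g_0$ be regular semisimple. Let $S$ be semisimple with centralizer $H$, and
assume that $0\leq v(\alpha(S))<R$ whenever $\alpha(S)\neq0$. Then
$Z\mapsto\iota(X,S+Z)$ has an expansion on $\f{h}_R$ of mass at most $C$, with all
$\xi_j\in\f{h}_{>-R}$.
\end{Prop}

\begin{proof}
We may assume that $G$ is semisimple. Let $\Dt$ be as in Theorem~\ref{T:spice}(a).

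Suppose that $R=1$. By Theorem~\ref{T:int}(a), the function $|D^H|^{1/2}\wh{\Dt}$ is
bounded by $C$ on $\f{h}_1=\varpi\f{h}_0$. Rescale by $\varpi$ using \ref{E:conv}(d), and
apply Lemma~\ref{L:sup} and Proposition~\ref{P:mass}.

Suppose that $R=0+$. By Lemma~\ref{L:nil} and Proposition~\ref{P:mass}, it suffices to
show that $\|\wh{\Dt}_z\|_{\nil}\leq C$ for $z\in\C{B}(H)$. The Lie algebra $\s{h}_z$ is
the centralizer of $\ov{S}$ in $\s{g}_z$. Let $e\in\f{h}_{z,0}$ have nilpotent
reduction. Then the $G_{z,0+}$-conjugates of $S+e+\f{h}_{z,0+}$ cover $S+e+\g_{z,0+}$
evenly. So $\wh{\Dt}_z(\ov{e})=(\wh{\mu}_X)_z(\ov{S}+\ov{e})$. For
$\s{L}\subseteq\s{H}_z$, property \ref{E:finite}(b) now gives
\[
\sR^{\s{h}_z}_{\s{l}}\wh{\Dt}_z(\ov{e})=\phi(\ov{S}+\ov{e}),\qquad\text{where }
\phi:=\sR^{\s{g}_z}_{\s{l}}(\wh{\mu}_X)_z.
\]
We have $\|\phi\|\leq C$, by Theorem~\ref{T:int}(b). The support of $(\mu_X)_z$ meets
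at most $C$ geometric orbits. So by \ref{E:finite}(b),(c), at most $C$ characters of
the center of $\s{l}$ occur in $\phi$. Hence the restriction of $\phi$ to
$\ov{S}+[\s{l},\s{l}](k)$ has root mean square at most $C$, as required.
\end{proof}

\begin{Prop}\label{P:char}
Let $\pi$ be an irreducible representation of depth zero with unitary central
character. Let $s$ be absolutely semisimple, with connected centralizer $H$. Then
$Z\mapsto\Phi_\pi(s\exp Z)$ has an expansion on $\f{h}_{0+}$ of mass at most $C$, with
all $\xi_j\in\f{h}_{0+}$.
\end{Prop}

\begin{proof}
{\bf Step 1.}
By \cite[Section 12]{AK}, there is a nilpotent distribution $\Dt$ on $\f{h}$ such that
$\Theta_\pi(s\exp Z)=\wh{\Dt}(Z)$ on $\f{h}_{0+}$. As before, it suffices to bound
$\|\wh{\Dt}_z\|_{\nil}$ for $z\in\C{B}(H)$.

The element $s$ acts on $\s{G}:=\s{G}_z$, with connected fixed group $\s{H}_z$. Rescale
$\pi(s)$ by a number of absolute value one, so that $\pi^{G_{z,0+}}$ becomes a
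representation of a finite group $\s{G}(k)\rtimes\lan s\ran$. Let $\chi$ be its
character. The covering argument of Proposition~\ref{P:desc} shows that, up to the
same factor, $\wh{\Dt}_z(e)=\chi(s\exp e)$ for nilpotent $e\in\s{h}_z(k)$.

\smallskip\noindent{\bf Step 2.}
We claim that $\pi^{G_{z,0+}}$ has length at most $C$ under $\s{G}(k)$. By \cite{MP},
$\pi$ embeds in a representation parabolically induced from a Levi subgroup $M$,
where the inducing representation is compactly induced from an irreducible cuspidal
representation $\tau$ of the stabilizer of a vertex. The product of the center of
$M(F)$ and the parahoric subgroup has index at most $C$ in this stabilizer. So $\tau$
has length at most $C$ under the parahoric subgroup. The $G_{z,0+}$-invariants of the
induced representation are a sum of at most $C$ Harish-Chandra inductions of
conjugates of $\tau$. This proves the claim. In particular, $\chi$ has norm at most
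$C$.

\smallskip\noindent{\bf Step 3.}
Let $\s{L}\subseteq\s{H}_z$ have connected center $\s{Z}$, and let $\s{M}$ be the
centralizer of $\s{Z}$ in $\s{G}$. Let $\chi'$ be the Lusztig restriction of $\chi$ to
$\s{M}(k)\rtimes\lan s\ran$. It is a virtual character, and it satisfies the group
analog of \ref{E:finite}(b) (see \cite[Section 2]{DM}). In particular,
$\chi'(s\exp e)=\sR_{\s{l}}\wh{\Dt}_z(e)$, up to the factor of Step 1.

Decompose the norm of $\chi'$ according to semisimple parts, and apply
\ref{E:finite}(a) to their connected centralizers. A semisimple $\s{G}(k)$-class
contains at most $C$ classes of $\s{M}(k)$, and centralizers in $\s{G}$ and $\s{M}$ have
at most $C$ components. So $\chi'$ has norm at most $C$. It is therefore a signed sum of
at most $C$ irreducible characters $\rho$.

Each $\rho$ satisfies $\sum_{y\in s\s{M}(k)}|\rho(y)|^2\leq|\s{M}(k)|$, and $|\rho|$ is
invariant under the central subgroup $\s{Z}(k)$. The elements of $s\s{Z}(k)$ have
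connected centralizer $\s{L}$ in $\s{M}$, and each is conjugate to at most $C$ others.
Keeping only those $y$ whose semisimple part is conjugate into $s\s{Z}(k)$, we get
\[
\frac{|\s{Z}(k)|}{|\s{L}(k)|}\sum_{e\in\s{l}(k)\text{ nilpotent}}|\rho(s\exp e)|^2\leq C.
\]
This is the required bound.
\end{proof}

\subsection{The proofs}

\begin{proof}[Proof of Theorem~\ref{T:lie}]
{\bf Step 1.}
We call the numbers $-v(\alpha(\xi))$ the \emph{dual breaks} of $\xi$. Let $R$ run
through the ordered set $\dots<n<n+<n+1<\dots$, where $n\in\B{Z}$. Let
$H_R\supseteq T_Y$ be the twisted Levi subgroup whose roots are those with
$v(\alpha(Y))\geq R$. Let $S_R$ be the projection of $Y$ to the center of its Lie
algebra $\f{h}^R$. Then $Y-S_R\in\f{h}^R_R$. We prove the following by induction on
$R$.

\smallskip
$(*)$ The function $Z\mapsto\iota(X,S_R+Z)$ has an expansion on $\f{h}^R_R$ of mass at
most $C$. Moreover, every dual break $\geq R$ of every $\xi_j$ is a dual break of $X$.
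\smallskip

For $R\ll0$ we have $H_R=G$, and $(*)$ is trivial. For $R\gg0$ we have $H_R=T_Y$ and
$S_R=Y$. The functions $\iota^{T_Y}(\xi_j,\cdot)$ are then unitary characters, so $(*)$
implies the theorem.

\smallskip\noindent{\bf Step 2.}
Let $R'$ be the successor of $R$. If $H_{R'}=H_R$, we keep the same expansion. The
other case occurs at most $\operatorname{rank}G$ times, so there we may multiply the
mass by $C$. After rescaling by a power of $\varpi$, we may assume that $R'$ is $0+$ or
$1$. Set $S:=S_{R'}-S_R$. Its centralizer in $H_R$ is $H_{R'}$, and its finite root
valuations in $H_R$ lie in $[0,R')$. It suffices to expand $\iota^{H_R}(\xi,S+\cdot)$ for
each $\xi=\xi_j$.

\smallskip\noindent{\bf Step 3.}
Let $M\subseteq H_R$ be the twisted Levi subgroup containing $T_\xi$ whose roots are
those with $-v(\alpha(\xi))<R'$. Write $\xi=\Gamma+\xi'$, with $\Gamma$ central in
$\f{m}$ and $\xi'\in[\f{m},\f{m}]$. We claim that $\xi'\in\f{m}_0$. If $R'=0+$, this holds
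by definition. If $R'=1$, then some $v(\alpha(Y))$ lies in $(0,1)$. By non-resonance
and $(*)$, the element $\xi$ then has no dual break in $(0,1)$, and the claim follows.

Apply Proposition~\ref{P:desc} to $M$, $\xi'$ and each $gS$, and multiply the result by
the character attached to $\Gamma$. This provides the expansions required in
Theorem~\ref{T:spice}(b), with mass at most $C$. That theorem gives an expansion of
$\iota^{H_R}(\xi,S+\cdot)$ on $\f{h}^{R'}_{R'}$ of mass at most $C$. The dual breaks
$\geq R'$ of the elements occurring in it are dual breaks of $\xi$. This proves $(*)$
for $R'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sc}]
If $\gm$ is not compact modulo the center, then $\Theta_\pi(\gm)=0$ (see \cite{Ca}).
Otherwise we write $\gm=s\exp Y$, where $s$ is absolutely semisimple with connected
centralizer $H$, and $Y\in\f{h}_{0+}$. The numbers $v(\alpha(Y))$, for roots $\alpha$ of
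$H$, are the positive breaks of $\gm$.

By \cite{Fi,FKS}, $\pi$ is given by the twisted Yu construction. By
Proposition~\ref{P:char} for $G^0$ and Theorem~\ref{T:spice}(c), the function
$\Phi_\pi(s\exp(\cdot))$ has an expansion on $\f{h}_{0+}$ of mass at most $C$. The
positive dual breaks of the elements occurring in it are breaks of $\pi$. So
Theorem~\ref{T:lie} for $H$ bounds every term at $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:zero}]
Suppose first that $\gm$ is compact modulo the center. Then Proposition~\ref{P:char}
and Theorem~\ref{T:int}(a) give the bound for every irreducible representation of depth
zero with unitary central character.

In general, let $P$ be the parabolic subgroup contracted by $\gm$, and let $M$ be its
Levi factor in which $\gm$ is compact modulo the center. By \cite{Ca}, we have
$\Phi_\pi(\gm)=\Phi_{r_P\pi}(\gm)$, where $r_P$ is the normalized Jacquet functor. The
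representation $r_P\pi$ has length at most $C$. By \cite{MP}, its constituents have
depth zero. Write each of them as $\pi'\otimes\omega$, where $\pi'$ has unitary central
character and $\omega$ is a positive unramified character. Since $\pi$ is tempered,
Casselman's criterion gives $\omega(\gm)\leq1$. It remains to apply the first case to
$\pi'$.
\end{proof}

\end{document}
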